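# Strictly nef vector bundles on projective spaces

Claude

*Autonomous unpublished manuscript*

*Abstract*: we show that the ampleness of a vector bundle cannot be tested on curves on any complex projective variety of dimension at least two. The very general rank two bundle obtained from sixteen points of the plane by Serre's construction is ample on every curve, and yet it is not big. This gives a negative answer to questions of Li–Ou–Yang and of Biswas–Hanumanthu–Nagaraj. We then construct, on every projective variety of dimension at least two, a non-ample bundle which is ample on each proper subvariety. The only projective manifolds of positive dimension on which all strictly nef bundles are ample are thus the curves of genus at most one. Finally, we prove that every coherent sheaf is a quotient of a vector bundle which is positive away from that quotient. In particular, nef, strictly nef and ample sheaves are quotients of vector bundles with the same property.

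## 1. Introduction

A line bundle is called strictly nef when it has positive degree on every curve. D. Mumford found a strictly nef line bundle which is not big, on a ruled surface over a curve of genus at least two. C. P. Ramanujam derived from it an example which is big without being ample (cf. [Har70]). Such line bundles do not exist on a Fano manifold, by the base point free theorem, nor on an abelian variety. Serrano's conjecture [Ser95] extends this to all manifolds with $-K_X$ nef.

A vector bundle $E$ is strictly nef when $\mathcal O_{\mathbf P(E)}(1)$ is. The question whether a strictly nef bundle is ample when $-K_X$ is nef appears in the work of D. Li, J. Liu, W. Ou and X. Yang [LOY19, LOY21]. I. Biswas, K. Hanumanthu and D. S. Nagaraj [BHN20] study the same question on abelian varieties and rational homogeneous spaces, under the stronger assumption that $E$ is ample on every curve. The answer is known to be positive for globally generated bundles [Gie71], for toric bundles [HMP10], for torus-equivariant bundles on $G/P$ [BHN20] and for tangent bundles [LOY19].

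We show that both questions have a negative answer, already in rank two on $\mathbf P^2$. Even bigness fails there: the very general extension
$$0\to\mathcal O\to E\to\mathcal I_\Gamma(4)\to 0,$$
where $\Gamma$ consists of sixteen points, is ample on every curve and is not big (theorem 3.1).

In higher dimension, it does not help to test ampleness on larger subvarieties. Every projective variety of dimension $n\geq 2$ carries a non-ample bundle which is ample on all proper subvarieties (theorem 4.1). This settles the two questions for every base manifold (corollary 4.4).

In the last part we give a general reason why the base has so little influence. On a projective variety with a very ample class $H$, any coherent sheaf $\mathcal F$ is a quotient of a vector bundle $E$ such that the stable base locus of $\mathcal O_{\mathbf P(E)}(1)-H$ lies in $\mathbf P(\mathcal F)$ (theorem 5.1). Thus $E$ is nef, strictly nef or ample exactly when $\mathcal F$ is. For instance, every nef line bundle on a subvariety of $\mathbf P^N$ is a quotient of a nef bundle on $\mathbf P^N$.

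The three constructions are independent of one another.

- The first one uses Nagata's theorem on sixteen points and his idea of specializing them to a quartic [Nag59]. On the special fibre we locate the curves of degree zero by means of a pencil, in the manner of Lesieutre and Ottem [LO16].
- The second one takes a direct image of Subramanian's higher dimensional version of Mumford's example [Sub89].
- The third one is a relative form of Gieseker's construction of ample quotients of negative bundles [Gie71]. It uses the substitution of high powers familiar from the work of Brotbek–Darondeau and Xie [BD18, Xie18].

## 2. Technical preliminaries

### 2.1. Positivity of coherent sheaves

We work over $\mathbf C$. Varieties and curves are reduced and irreducible, and "very general" means outside a countable union of proper closed subsets.

For a coherent sheaf $\mathcal F$ on a projective variety $X$, we denote by $\pi:\mathbf P(\mathcal F)\to X$ the scheme of one-dimensional quotients, and by $\xi$ its tautological line bundle. Pull-backs of a class $H$ on $X$ are still denoted by $H$. We say that $\mathcal F$ is nef, strictly nef or ample when $\xi$ is, and that a vector bundle is big when $\xi$ is.

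The first three properties pass to quotients. For vector bundles, they are also preserved by finite pull-backs, and ampleness can be checked after a finite surjective pull-back. A bundle which is ample on every curve is strictly nef. We refer to [Laz04] for these facts and for the Nakai–Moishezon criterion.

If $H$ is ample on $X$, then $\xi+aH$ is ample for $a\gg0$. This gives the following form of the Barton–Kleiman criterion.

**Lemma 2.1.** *A coherent sheaf is ample iff $\xi-\delta H$ is nef for some $\delta>0$. For a vector bundle $E$, the class $\xi-\delta H$ is nef iff*
$$\deg Q\geq\delta\deg f^*H$$
*for every non-constant map $f:C\to X$ from a smooth projective curve and every quotient line bundle $Q$ of $f^*E$.*

In checking this inequality we may of course replace $C$ by a finite cover. We will also need the following

**Lemma 2.2.** *Let $p:Z\to X$ be a finite morphism of projective schemes, $L$ an ample line bundle on $Z$ and $H$ a very ample one on $X$. Then $p_*(L^m)\otimes H^{-1}$ is globally generated for $m\gg0$.*

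*Proof*: for $m\gg0$, Serre vanishing gives $H^i(Z,L^m\otimes p^*H^{-1-i})=0$ for all $i>0$. The sheaf in question is then $0$-regular in the sense of Castelnuovo–Mumford, qed.

### 2.2. Two facts about surfaces

**Nagata's theorem** [Nag59]. *On the blow-up of $\mathbf P^2$ at sixteen very general points, with exceptional curves $e_i$, the class $4H-\sum e_i$ is strictly nef.*

**Zariski's lemma** [BHPV04, III.8.2]. *Let $F$ be a fibre of a proper surjective morphism with connected fibres from a smooth surface to a smooth curve. A divisor supported on $F$ which has degree zero on each component of $F$ is a rational multiple of $F$.*

### 2.3. Flat projective bundles

The next result is due to Mumford for $n=2$, and to Subramanian [Sub89] in higher dimension. We include a short proof.

**Proposition 2.3.** *For every $n\geq2$ there is a projective $n$-fold $Z$, smooth and connected, with a nef line bundle $L$ such that $L^n=0$ and $L$ is ample on every proper subvariety.*

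*Proof*: the fundamental group of a curve of genus two maps onto a free group of rank two, and $SU(n)$ has a dense subgroup with two generators. We thus get a unitary flat bundle $V$ of rank $n$ with dense monodromy in $SU(n)$. Set $Z=\mathbf P(V)$ and $L=\xi$.

The Fubini–Study form induces a semipositive form $\theta\in c_1(L)$ of constant rank $n-1$. Its kernel defines the horizontal foliation, all of whose leaves are dense. In particular $L$ is nef and $L^n=0$.

Let $W$ be a subvariety of dimension $k\geq1$ with $L^k\cdot W=0$. Then $\theta$ is degenerate on the tangent space of $W$ at every smooth point. Since $\theta$ is semipositive, this tangent space contains the kernel of $\theta$. Therefore $W$ contains an open piece of a leaf, hence the whole leaf, and $W=Z$. The Nakai–Moishezon criterion concludes the proof.

## 3. A rank two bundle on the plane

### 3.1. The construction

Let $U\subset(\mathbf P^2)^{16}$ be the set of configurations $\Gamma$ of distinct points, not all on a line. We consider the extensions
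$$0\to\mathcal O\xrightarrow{\ s\ }E\to\mathcal I_\Gamma(4)\to0.\tag{1}$$
We have $\mathrm{Hom}(\mathcal I_\Gamma(4),\mathcal O)=0$. By Serre duality, $\mathrm{Ext}^1(\mathcal I_\Gamma(4),\mathcal O)$ is dual to $H^1(\mathcal I_\Gamma(1))$, which has dimension $13$ for every $\Gamma\in U$. These spaces thus form a vector bundle over $U$, whose total space carries a universal extension [Lan83].

Let $T$ be the open subset of this total space where $E$ is locally free. We will see in 3.2 that $T$ is non-empty. It is then an irreducible variety which dominates $U$.

**Theorem 3.1.** *For $t\in T$ very general, the bundle $E_t$ is ample on every curve of $\mathbf P^2$, and is not big.*

We write $\mathcal P\to T$ for the family of the threefolds $P_t=\mathbf P(E_t)$. Since $c_1(E_t)=4H$ and $c_2(E_t)=16$, we have
$$\xi^3=c_1^2-c_2=0.$$
Seen as a section of $\xi$, the section $s$ vanishes on the surface $S_t=\mathbf P(\mathcal I_\Gamma(4))$. This is the blow-up of $\mathbf P^2$ along $\Gamma$, and $\xi_{|S_t}=4H-\sum e_i$.

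Nagata's theorem takes care of the curves contained in $S_t$. The main point is to show that no curve of $P_t$ is disjoint from $S_t$.

### 3.2. A special member

**Proposition 3.2.** *There is a point $t_0\in T$ with the following properties:*

(i) *$\xi$ is nef on $P_{t_0}$;*

(ii) *$P_{t_0}$ contains exactly one curve $\widetilde B$ with $\xi\cdot\widetilde B=0$;*

(iii) *$\widetilde B$ is smooth, and $\xi_{|\widetilde B}$ is not torsion.*

*Proof*: fix a smooth plane quartic $B$. We first choose a pencil on it.

**Lemma 3.3.** *There exist a line bundle $M$ of degree $16$ on $B$ and a base point free pencil $V\subset H^0(B,M)$ such that:*

(a) *$N:=\mathcal O_B(4)\otimes M^{-1}$ is not torsion;*

(b) *every divisor of the pencil has all its multiplicities at most $2$;*

(c) *if a divisor $D\in|\mathcal O_B(d)|$, $d\geq1$, has at least two points in its support, then this support is contained in no divisor of the pencil.*

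*Proof*: in the symmetric product $B^{(16)}$, the divisors with a point of multiplicity at least $3$ form a subset of dimension $14$.

Next, fix $2\leq k\leq16$ and positive integers $m_1,\dots,m_k$, and consider the map
$$B^k\to\mathrm{Pic}(B),\qquad (x_1,\dots,x_k)\mapsto\mathcal O_B\Big(\sum m_ix_i\Big).$$
The image of its differential is spanned by the canonical images of the $x_i$. Since $B$ is canonically embedded, the differential has rank at least $2$ wherever the $x_i$ are distinct. The tuples of distinct points with $\sum m_ix_i\in|\mathcal O_B(d)|$ therefore depend on at most $k-2$ parameters. The divisors of degree $16$ containing such a tuple depend on at most $14$ parameters.

The divisors excluded by (b) and (c) thus lie in countably many closed subsets of $B^{(16)}$ of dimension at most $14$. Now $B^{(16)}\to\mathrm{Pic}^{16}(B)$ is a $\mathbf P^{13}$-bundle over a threefold. For $M$ very general, (a) holds and each of these subsets meets $|M|$ in dimension at most $11$. A very general line in $|M|$ misses all of them and has no base point, qed.

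Following [Laz86], we define a vector bundle $E$ of rank two on $\mathbf P^2$ by
$$0\to E^*\to V\otimes\mathcal O\to M\to0.$$
Its determinant is $\mathcal O(4)$, and the dual sequence reads
$$0\to V^*\otimes\mathcal O\to E\to N\to0.\tag{2}$$

Let $\sigma\in V^*$ be non-zero, and let $v\in V$ span its kernel. The cokernel of $\sigma:E^*\to\mathcal O$ is $M/v\mathcal O_B$. The zero scheme $\Gamma_\sigma$ of $\sigma\in H^0(E)$ is therefore the divisor of $v$ on $B$. For general $\sigma$ it consists of sixteen distinct points, which cannot be collinear. The Koszul complex of such a section is an extension of the form (1), and defines our point $t_0\in T$.

By (2), the base locus of the pencil $V^*\subset H^0(\mathbf P(E),\xi)$ is the curve $\widetilde B:=\mathbf P(N)\simeq B$, on which $\xi$ restricts to $N$. Since $N$ has degree zero, (i) and (iii) follow.

To prove (ii), suppose that $C\neq\widetilde B$ is a curve with $\xi\cdot C=0$. Some $\sigma'\in V^*$ does not vanish identically on $C$, and it then vanishes nowhere on $C$. The quotient by $\sigma'$ of any element of $V^*$ is constant on $C$, so that some non-zero $\sigma\in V^*$ vanishes identically on $C$.

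The curve $C$ is not a fibre of $\pi$, and the divisor of $\sigma$ in $\mathbf P(E)$ projects isomorphically onto $\mathbf P^2$ away from $\Gamma_\sigma$. Hence $C$ maps birationally onto a plane curve $\overline C$, of degree $d$ say.

Let $f:C'\to\overline C$ be the normalization. In the quotient line bundle $\xi$ of $f^*E$, the section $\sigma'$ maps to a generator and $\sigma$ maps to zero. Thus $f^*E=\mathcal O\sigma'\oplus K$, with $\sigma$ a section of $K$. It follows that $f^*(\sigma\wedge\sigma')$ and $f^*\sigma$ have the same vanishing order at every point of $C'$.

But $\sigma\wedge\sigma'$ is an equation of $B$, so we first get $\overline C\cap B\subset\Gamma_\sigma$ as sets. Furthermore, by (b), the ideal of $\Gamma_\sigma$ at any point $x$ contains $\mathfrak m_x^2$. Summing the vanishing orders over the points of $C'$ above $x$, we obtain
$$(\overline C\cdot B)_x\leq2\,\mathrm{mult}_x\overline C\leq2d.$$
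Since $\overline C\cdot B=4d$, the divisor $\overline C_{|B}\in|\mathcal O_B(d)|$ has at least two points in its support, and this support lies in $\Gamma_\sigma$. This contradicts (c), and concludes the proof of proposition 3.2.

### 3.3. The very general member

**Proposition 3.4.** *For $t\in T$ very general, every curve of $P_t$ meets $S_t$.*

*Proof*: the curves contained in some $P_t$ and disjoint from $S_t$ are parametrized by an open subscheme of the relative Hilbert scheme of $\mathcal P\to T$. This subscheme has countably many irreducible components, and we have to see that none of them dominates $T$.

Suppose that one does. Choose a curve in $T$ through $t_0$ which meets a dense open subset of its image, and lift it to that component after a finite base change. Taking the closure of the resulting family of curves and resolving its singularities, we get:

- a smooth pointed curve $(\Delta,0)\to(T,t_0)$;
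- a smooth surface $\mathcal C$, with a proper surjective morphism $\mathcal C\to\Delta$ with connected fibres;
- a morphism $g:\mathcal C\to\mathcal P$ over $T$, which maps the general fibre of $\mathcal C$ onto a curve on which $s$ does not vanish.

The divisor of the section $g^*s$ of $g^*\xi$ is then supported on fibres. In particular $g^*\xi$ has degree zero on the fibre $\mathcal C_0$. Since $\xi$ is nef on $P_{t_0}$, it has degree zero on each component of $\mathcal C_0$.

By Zariski's lemma, the part of the divisor of $g^*s$ supported on $\mathcal C_0$ is a rational multiple of $\mathcal C_0$. Some positive power of $g^*\xi$ is therefore trivial in a neighbourhood of $\mathcal C_0$.

On the other hand, the pull-back of a relatively ample class on $\mathcal P$ has positive degree on $\mathcal C_0$, so that some component $C_1$ of $\mathcal C_0$ is not contracted by $g$. By (ii) of proposition 3.2, it maps onto $\widetilde B$. The pull-back of $\xi_{|\widetilde B}$ to the normalization of $C_1$ is torsion. Taking the norm, we find that $\xi_{|\widetilde B}$ itself is torsion, against (iii), qed.

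We can now prove theorem 3.1. Let $t$ be very general, so that $\Gamma$ is very general as well. A curve of $P_t$ not contained in $S_t$ has positive $\xi$-degree by proposition 3.4. A curve contained in $S_t$ has positive $\xi$-degree by Nagata's theorem. Thus $\xi$ is strictly nef, and it is not big since $\xi^3=0$.

If $C\subset\mathbf P^2$ is a curve, then $\xi^2\cdot\pi^{-1}(C)=4\deg C>0$. Hence $\xi$ is ample on $\pi^{-1}(C)$ by the Nakai–Moishezon criterion, and the theorem is proved.

Pulling back by a finite morphism onto $\mathbf P^2$, we get the

**Corollary 3.5.** *Every projective surface carries a rank two bundle which is ample on every curve and is not big.*

**Remark**: if one only asks for non-ampleness, there is a shortcut in the spirit of Ramanujam's example. For $\Gamma$ very general, Serre's construction gives a locally free extension of $\mathcal I_\Gamma(4)$ by $\mathcal O(2)$, the Cayley–Bacharach condition being empty. The blown-up plane $S$ now has class $\xi-2H$, so that $\xi$ is positive on every curve not contained in $S$. Thus $\xi$ is strictly nef by Nagata's theorem, while $\xi^2\cdot S=0$. This bundle is big.

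## 4. Bundles which are ample on all proper subvarieties

**Theorem 4.1.** *Every projective variety $X$ of dimension $n\geq2$ carries a vector bundle which is ample on every proper subvariety of $X$, and is not ample.*

A finite surjective morphism $X\to\mathbf P^n$ maps proper subvarieties to proper subvarieties. It is therefore enough to treat the case $X=\mathbf P^n$.

### 4.1. The conjugates of a line bundle

Let $(Z,L)$ be as in proposition 2.3. We embed $Z$ in a projective space and take a general linear projection $p:Z\to\mathbf P^n$. It is finite and flat, of some degree $d\geq2$.

Over a general line, $p$ restricts to a Lefschetz pencil on a smooth connected curve. The monodromy group of $p$ thus contains a transitive subgroup generated by transpositions, and is the full symmetric group.

Let $\rho:\widetilde Z\to\mathbf P^n$ be the Galois closure of $p$, with $\widetilde Z$ normal. Denote by $p_1,\dots,p_d:\widetilde Z\to Z$ the finite morphisms over $\mathbf P^n$, and set $L_i=p_i^*L$. Each $L_i$ is nef, is ample on every proper subvariety of $\widetilde Z$, and satisfies $L_i^n=0$.

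**Lemma 4.2.** *For $i\neq j$, the class $L_i+L_j$ is ample.*

*Proof*: by the Nakai–Moishezon criterion it is enough to see that $(L_i+L_j)^n>0$. Since both classes are nef, this will follow from $L_i^{n-1}\cdot L_j>0$.

The sum of all the $L_j$ is the pull-back of the norm of $L$, so it equals $aH$ for some integer $a$. We have $a>0$ because the $L_j$ are positive on curves. Since $L_i$ is ample on a divisor of $|H|$, we get
$$\sum_{j\neq i}L_i^{n-1}\cdot L_j=a\,L_i^{n-1}\cdot H>0.$$
The Galois group is doubly transitive on the indices, so all the terms of this sum are equal, qed.

We fix $\varepsilon>0$ such that $L_i+L_j-2\varepsilon H$ is nef for all $i\neq j$. On any curve $C\subset\widetilde Z$, at most one of the $L_i$ can then have degree less than $\varepsilon H\cdot C$.

### 4.2. The direct image

We consider the vector bundle $E=p_*(L^m)$, of rank $d$. It is never ample, since $p^*E$ has the non-ample quotient $L^m$.

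**Proposition 4.3.** *The following holds for $m\gg0$. Let $g:C\to\widetilde Z$ be a non-constant map from a smooth projective curve, and set $f=\rho\circ g$. Then every quotient line bundle $Q$ of $f^*E$ satisfies*
$$\deg Q\geq\min\big\{\deg f^*H,\ m\deg g^*L_1,\ \dots,\ m\deg g^*L_d\big\}.$$

*Proof*: let $R\subset\mathbf P^n$ be the discriminant divisor of $p$, and $b$ its degree. The evaluation maps $\rho^*E\to L_i^m$ are surjective, and define a morphism
$$u:\rho^*E\to\bigoplus_iL_i^m.$$
Since $p$ is finite, $L$ is trivial over the preimages of small enough open subsets of $\mathbf P^n$. In such trivializations $u$ does not depend on $m$, and $(\det u)^2$ is an equation of $\rho^*R$. By Cramer's rule, there is a morphism
$$v:\bigoplus_iL_i^m(-\rho^*R)\to\rho^*E$$
such that $u\circ v$ is the natural inclusion. Both $u$ and $v$ are isomorphisms away from $\rho^{-1}(R)$.

The line bundle $L$ is ample on the scheme $p^{-1}(R)$, and $E_{|R}$ is the direct image of $L^m_{|p^{-1}(R)}$. By lemma 2.2, we may thus take $m$ so large that $E(-1)_{|R}$ is globally generated and $m\varepsilon-b\geq1$.

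If $f(C)\subset R$, we get at once $\deg Q\geq\deg f^*H$.

Otherwise, number the indices so that $\deg g^*L_j\geq\varepsilon\deg f^*H$ for all $j\geq2$. Let $K$ be the kernel of the surjection $f^*E\to g^*L_1^m$. If $K$ maps to zero in $Q$, then $Q\simeq g^*L_1^m$ and we are done.

If not, observe that $v$ induces a generically surjective morphism
$$\bigoplus_{j\geq2}g^*L_j^m(-f^*R)\to K.$$
One of these summands therefore maps non-trivially to $Q$, and
$$\deg Q\geq(m\varepsilon-b)\deg f^*H\geq\deg f^*H,$$
as desired.

To finish the proof of theorem 4.1, fix such an $m$ and let $W\subset\mathbf P^n$ be a proper subvariety. The $L_i$ are ample on $\rho^{-1}(W)$, so there is $0<\delta\leq1$ such that all the classes $mL_i-\delta H$ are nef there.

Any non-constant map $f:C\to W$ lifts to $\widetilde Z$ after a finite cover of $C$. Proposition 4.3 then yields $\deg Q\geq\delta\deg f^*H$ for every quotient line bundle $Q$ of $f^*E$. By lemma 2.1, $E_{|W}$ is ample, qed.

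### 4.3. When are strictly nef bundles ample?

**Corollary 4.4.** *Let $X$ be a connected projective manifold of positive dimension.*

(i) *Every vector bundle on $X$ which is ample on all curves is ample iff $X$ is a curve.*

(ii) *Every strictly nef vector bundle on $X$ is ample iff $X$ is a curve of genus $0$ or $1$.*

*Proof*: by theorem 4.1, only (ii) for curves remains, and this case is classical. Mumford's bundles exist on every curve of genus at least two, and the case of $\mathbf P^1$ is clear.

On an elliptic curve, a nef bundle which is not ample has a semistable quotient of degree zero [Har71]. The latter has a quotient line bundle of degree zero by Atiyah's classification [Ati57], so the bundle is not strictly nef, qed.

## 5. Coherent sheaves as quotients of positive bundles

### 5.1. Prescribing the base locus

**Theorem 5.1.** *Let $X$ be a projective variety of dimension $n\geq1$ and $H$ a very ample line bundle on $X$. Let $\mathcal F$ be a coherent sheaf whose fibres have dimension at most $e$. Then there exist a vector bundle $E$ of rank $e+2n$, a surjection $E\to\mathcal F$ and an integer $c>0$ such that $c(\xi-H)$ is generated by its global sections at every point of $\mathbf P(E)\setminus\mathbf P(\mathcal F)$.*

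*Proof*: we begin with a standard estimate (cf. [Ben11]). We write $R_k=H^0(\mathbf P^n,\mathcal O(k))$.

**Lemma 5.2.** *The tuples $(g_1,\dots,g_n)\in R_k^{\,n}$ with infinitely many common zeros form a closed subset of codimension at least $k+1$.*

*Proof*: closedness follows from the semicontinuity of the fibre dimension. For such a tuple, there is an index $i\leq n$ such that $g_1,\dots,g_{i-1}$ cut out a set of pure dimension $n-i+1\geq1$, and $g_i$ vanishes on one of its components. This imposes at least $k+1$ linear conditions on $g_i$, since any $k+1$ distinct points impose independent conditions on forms of degree $k$, qed.

Choose a surjection $V=\mathcal O(-aH)^{\oplus r}\to\mathcal F$ with $r\geq e+3n$, and let $K$ be its kernel. Set
$$P=\mathbf P(V)=X\times\mathbf P^{r-1},\qquad Z=\mathbf P(\mathcal F)\subset P.$$
Fix $b>\max(a,0)$ such that $K(bH)$ is globally generated. The class $A=\xi+bH$ is ample on $P$. The space $W=H^0(X,K(bH))$ is a space of sections of $A$ whose common zero set is $Z$. At each $x\in X$, it spans a subspace of dimension at least $r-e$ in the fibre of $V(bH)$.

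Put $k=\dim P$ and $l=r-e-2n$, so that $l\geq n$. We choose general elements
$$\sigma_1,\dots,\sigma_l\in W\otimes R_k.$$
They can be seen as sections of $V(bH)\boxtimes\mathcal O(k)$ on $X\times\mathbf P^n$, or as sections of $A\boxtimes\mathcal O(k)$ on $P\times\mathbf P^n$. Let $Y\subset P\times\mathbf P^n$ be their zero scheme, and $q:Y\to P$ the projection. We claim that:

(a) the $\sigma_i$ are linearly independent at every point of $X\times\mathbf P^n$;

(b) $q$ is finite over $P\setminus Z$.

At a given point of $X\times\mathbf P^n$, the values of the $\sigma_i$ range over all $l$-tuples in a vector space of dimension at least $l+2n$. Linear dependence is thus a condition of codimension at least $2n+1$, which proves (a).

At a given point of $P\setminus Z$, the values of $\sigma_1,\dots,\sigma_n$ range over all of $R_k^{\,n}$. By lemma 5.2, having an infinite fibre there is a condition of codimension greater than $\dim P$. Since $q$ is proper, (b) follows.

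Let $h$ be the pull-back to $Y$ of $\mathcal O_{\mathbf P^n}(1)$. Since $A$ is ample, there is $c>0$ such that $q_*(h^{-1})\otimes A^c$ is globally generated. The map $q^*q_*(h^{-1})\to h^{-1}$ is surjective wherever $q$ is finite. Consequently,
$$cA-h\ \text{ is generated by its global sections at every point of }\ Y\setminus q^{-1}(Z).\tag{3}$$

We now tie the auxiliary projective space to $X$. Take sections $x_0,\dots,x_n$ of $H$ with no common zero, set $N=c(b+1)$, and consider
$$\varphi=(x_0^N:\dots:x_n^N):X\to\mathbf P^n.$$
The restrictions of the $\sigma_i$ to the graph of $\varphi$ define a morphism
$$\mathcal O(-(b+kN)H)^{\oplus l}\to V.$$
It factors through $K$, and it is injective on every fibre by (a). Its cokernel $E$ is therefore a vector bundle of rank $r-l=e+2n$ which surjects onto $\mathcal F$.

The map $y\mapsto(y,\varphi(\pi(y)))$ sends $\mathbf P(E)\subset P$ into $Y$, and its composition with $q$ is the inclusion. It pulls $cA-h$ back to
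$$c\xi+cbH-NH=c(\xi-H).$$
In view of (3), this concludes the proof of theorem 5.1.

### 5.2. Consequences

**Corollary 5.3.** *Let $E\to\mathcal F$ be as in theorem 5.1, and let $X'\subset X$ be any subvariety. Then $E_{|X'}$ is nef (resp. strictly nef, ample) iff $\mathcal F_{|X'}$ is. In particular, every nef (resp. strictly nef, ample) coherent sheaf on a projective variety is a quotient of a nef (resp. strictly nef, ample) vector bundle.*

*Proof*: the three properties pass to quotients. Conversely, a curve $C\subset\mathbf P(E_{|X'})$ not contained in $\mathbf P(\mathcal F)$ satisfies $\xi\cdot C\geq H\cdot C$. Since $\xi$ is ample on the fibres of $\pi$, such a curve has $\xi\cdot C>0$. This settles the nef and the strictly nef cases.

If $\mathcal F_{|X'}$ is ample, then $\xi-\delta H$ is nef on $\mathbf P(\mathcal F_{|X'})$ for some $0<\delta\leq1$. It is then nef on $\mathbf P(E_{|X'})$, and lemma 2.1 applies, qed.

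Take for instance for $\mathcal F$ the bundle of theorem 3.1, placed on a plane in $\mathbf P^n$. We obtain on $\mathbf P^n$, and hence on every projective variety of dimension $n\geq2$, a non-ample bundle of rank $2n+2$ which is ample on every curve.

The same argument works in families.

**Corollary 5.4.** *Let $T$ be a quasi-projective variety, $\mathcal Z\subset\mathbf P^N\times T$ a closed subscheme with $N\geq1$, and $\mathcal L$ a line bundle on $\mathcal Z$. There is a vector bundle $E$ on $\mathbf P^N\times T$ such that, for every $t\in T$, the bundle $E_t$ on $\mathbf P^N$ is nef iff $\mathcal L_t$ is nef on $\mathcal Z_t$.*

*Proof*: extend $\mathcal L$ to a coherent sheaf on $\mathbf P^N\times\overline T$, where $\overline T$ is a projective closure of $T$. Then apply corollary 5.3 to the subvarieties $\mathbf P^N\times\{t\}$, qed.

Lesieutre [Les14] has shown that nefness of real divisors is not a Zariski open condition in families. We do not settle the corresponding question for line bundles over $\mathbf C$. Corollary 5.4 shows that it is equivalent to its special case for families of vector bundles on projective spaces.

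## 6. References

- **[Ati57]** Atiyah, M. F. — *Vector bundles over an elliptic curve*, Proc. London Math. Soc. **7** (1957), 414–452.
- **[BHPV04]** Barth, W.; Hulek, K.; Peters, C.; Van de Ven, A. — *Compact complex surfaces*, second edition, Springer (2004).
- **[Ben11]** Benoist, O. — *Le théorème de Bertini en famille*, Bull. Soc. Math. France **139** (2011), 555–569.
- **[BHN20]** Biswas, I.; Hanumanthu, K.; Nagaraj, D. S. — *Positivity of vector bundles on homogeneous varieties*, Internat. J. Math. **31** (2020).
- **[BD18]** Brotbek, D.; Darondeau, L. — *Complete intersection varieties with ample cotangent bundles*, Invent. Math. **212** (2018), 913–940.
- **[Gie71]** Gieseker, D. — *$p$-ample bundles and their Chern classes*, Nagoya Math. J. **43** (1971), 91–116.
- **[Har70]** Hartshorne, R. — *Ample subvarieties of algebraic varieties*, Lecture Notes in Math. **156**, Springer (1970).
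- **[Har71]** Hartshorne, R. — *Ample vector bundles on curves*, Nagoya Math. J. **43** (1971), 73–89.
- **[HMP10]** Hering, M.; Mustață, M.; Payne, S. — *Positivity properties of toric vector bundles*, Ann. Inst. Fourier **60** (2010), 607–640.
- **[Lan83]** Lange, H. — *Universal families of extensions*, J. Algebra **83** (1983), 101–112.
- **[Laz86]** Lazarsfeld, R. — *Brill–Noether–Petri without degenerations*, J. Differential Geom. **23** (1986), 299–307.
- **[Laz04]** Lazarsfeld, R. — *Positivity in algebraic geometry I, II*, Springer (2004).
- **[Les14]** Lesieutre, J. — *The diminished base locus is not always closed*, Compos. Math. **150** (2014), 1729–1741.
- **[LO16]** Lesieutre, J.; Ottem, J. C. — *Curves disjoint from a nef divisor*, Michigan Math. J. **65** (2016), 321–332.
- **[LOY19]** Li, D.; Ou, W.; Yang, X. — *On projective varieties with strictly nef tangent bundles*, J. Math. Pures Appl. **128** (2019), 140–151.
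- **[LOY21]** Liu, J.; Ou, W.; Yang, X. — *Strictly nef vector bundles and characterizations of $\mathbf P^n$*, Complex Manifolds **8** (2021), 148–159.
- **[Nag59]** Nagata, M. — *On the 14-th problem of Hilbert*, Amer. J. Math. **81** (1959), 766–772.
- **[Ser95]** Serrano, F. — *Strictly nef divisors and Fano threefolds*, J. Reine Angew. Math. **464** (1995), 187–206.
- **[Sub89]** Subramanian, S. — *Mumford's example and a general construction*, Proc. Indian Acad. Sci. Math. Sci. **99** (1989), 197–208.
- **[Xie18]** Xie, S.-Y. — *On the ampleness of the cotangent bundles of complete intersections*, Invent. Math. **212** (2018), 941–996.
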